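\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newenvironment{pf}{\noindent{\it Proof:}\ }{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Torus diffeomorphisms that remain minimal\\[2mm] under all small smooth perturbations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that smooth perturbations cannot always destroy minimality. For every $d\geq 2$ and $1\leq r<d+1$, we construct a $C^r$ diffeomorphism $f$ of the $d$-torus, smooth except at one point, such that $\psi\circ f$ is topologically conjugate to one and the same minimal translation for every $\psi$ in a $C^\infty$ neighborhood of the identity. In particular, there is a minimal $C^2$ diffeomorphism of the two-torus for which no small smooth perturbation of this form has a periodic orbit. Its rotation vector is totally irrational and mode locked: it does not change when a small constant is added to $f$.
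\end{abstract}

\section{Introduction and main results}

This paper is about the stability of minimal dynamics on tori. On the circle, an irrational rotation number is always fragile: arbitrarily small rotations change it, and periodic orbits appear. One would like to know whether some simple perturbation has this effect in higher dimensions.

For diffeomorphisms of $\T^2$ homotopic to Dehn twists, Addas-Zanata, Tal and Garcia \cite{aztg} asked whether the minimal ones have empty interior in the $C^r$ topology, $r\geq 2$, and whether a natural perturbation destroys minimality. They proposed to prove that irrational rotation numbers are unstable, as had been done for twist maps in \cite{az2}. The same questions arise in the homotopy class of the identity. In both classes they are closely tied to the $C^r$ closing problem, see \cite{hermanicm}.

The known results point towards instability. Non-rational extreme points of rotation sets can be moved by $C^0$-small perturbations \cite{az1}, and Pugh's closing lemma \cite{pugh} creates periodic orbits by $C^1$-small ones. For area preserving surface diffeomorphisms, the closing lemma holds in class $C^\infty$ \cite{ai,cgpz,eh}. Herman \cite{herman91} found Hamiltonian systems for which it fails, but there a cohomological constraint on the perturbation freezes the frequencies. On the torus, translations are not subject to such a constraint.

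Here we prove that, in the homotopy class of the identity, an irrational rotation vector can resist all small smooth perturbations at once. We first fix some notation.

\medskip
{\large\bf Definitions:}
\begin{enumerate}
\item Let $\T^d=\R^d/\Z^d$ and $\tau_c(z)=z+c$. The open ball of radius $a$ about the origin, in $\R^d$ or in $\T^d$, is $B_a$, and $B=B_1\subset\R^d$. The distance from $x$ to the integer lattice is $\|x\|$.

\item A map of $\T^d$ homotopic to the identity is written $\id+u$, with $u$ periodic, and is identified with this lift. The $C^j$ norm is denoted $\|\cdot\|_j$; it is a H\"older norm when $j$ is not an integer.

\item The rotation set $\rho(g)$ of such a lift consists of all limits of sequences $(g^{n_i}(z_i)-z_i)/n_i$ with $n_i\to\infty$, see \cite{mz}.

\item A vector $\omega\in\R^d$ is badly approximable if $\|q\omega\|\geq c\,q^{-1/d}$ for some $c>0$ and all integers $q\geq1$. An example is $(2^{1/(d+1)},\dots,2^{d/(d+1)})$. We fix such a vector and write $R=\tau_\omega$. This translation is minimal.
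\end{enumerate}

Our main result is the following.

\begin{theorem}\label{main}
Let $d\geq2$ and $1\leq r<d+1$. There is an integer $s$ such that every $C^r$ neighborhood of $R$ contains a $C^r$ diffeomorphism $f$, of class $C^\infty$ outside the origin, with this property. For some $\eta>0$ and every $C^s$ diffeomorphism $\psi$ with $\|\psi-\id\|_s\leq\eta$,
$$\psi\circ f=G\circ R\circ G^{-1},$$
where $G$ is a homeomorphism homotopic to the identity. Moreover, $G$ and $G^{-1}$ are H\"older continuous with every exponent smaller than $1$.
\end{theorem}

So $f$ is structurally stable with respect to smooth perturbations, although it has no periodic points. In dimension two, this covers the regularity $C^2$.

\begin{corollary}\label{cor1}
For $2\leq r<3$, there is a $C^r$ diffeomorphism $f$ of $\T^2$ such that $\psi\circ f$ and $f\circ\psi$ are minimal for all $\psi$ in a $C^\infty$ neighborhood of the identity. Furthermore, $\rho(f+c)=\{\omega\}$ for all sufficiently small $c\in\R^2$.
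\end{corollary}

The construction also rules out a uniform closing lemma for smooth maps, if only their $C^r$ size is controlled.

\begin{corollary}\label{cor2}
Let $d,r,s$ be as in Theorem \ref{main}, and let $\mathcal U$ be a $C^r$ neighborhood of $R$. There is $\eta>0$ such that, for every $q_0$, some $C^\infty$ diffeomorphism $g\in\mathcal U$ has this property: if $\|\psi-\id\|_s\leq\eta$, then $\psi\circ g$ has no periodic point of period at most $q_0$.
\end{corollary}

The next elementary result shows that the examples cannot be conservative, and that the conjugacy cannot be $C^1$.

\begin{proposition}\label{limits}
Let $f$ be a homeomorphism of $\T^d$ homotopic to the identity, with $\rho(f)=\{\omega\}$. Suppose that $f$ preserves Lebesgue measure, or that it is conjugate to $R$ by a $C^1$ diffeomorphism homotopic to the identity. Then there is a $C^\infty$ flow $\psi_\epsilon$ such that $\rho(\psi_\epsilon\circ f)\neq\{\omega\}$ for all $\epsilon>0$.
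\end{proposition}

The number $d+1$ is the threshold beyond which KAM theory gives $C^1$ conjugacies for such frequencies; see \cite{paulusch} for the statement for flows on $\T^{d+1}$. So one should not expect examples close to $R$ when $r>d+1$.

Let us be clear about what is not proved. In Theorem \ref{main} the perturbation is smoother than the map, so we do not obtain a $C^r$-open set of minimal diffeomorphisms. The questions of \cite{aztg} also remain open in the Dehn twist classes themselves. There the cohomological equation over the affine model has infinitely many obstructions, and our reduction to finitely many parameters is not available.

The proof starts from a simple computation. If $f=kRk^{-1}$ with $k$ smooth, the rotation vectors of $f+c$ are
$$\omega+\Big(\int_{\T^d}(Dk)^{-1}\Big)c+o(|c|).$$
This integral is positive on the circle, and it is the identity matrix if $k$ preserves volume. In general it can vanish. We construct perturbations supported near the origin that make the rotation vector insensitive to errors up to any given order, and that correct the conjugacy near the origin to the same order. The map $f$ is $R$ composed with infinitely many of them, at smaller and smaller scales.

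Several ingredients are classical. We use successive conjugations as in Anosov and Katok \cite{ak}, spread one large move over many returns as in \cite{pugh}, and use the usual KAM iteration (see \cite{herman79}). Lemma \ref{control} adapts the averaging and Lie bracket methods of geometric control theory, see \cite{ac}. Cancelling an unknown error by changes of frame is also the principle of dynamical decoupling in quantum control \cite{klv}.

Section 2 builds the perturbation at one scale. Section 3 carries out the induction and proves the results stated above.

\section{Basic Tools}

In this section we fix $d\geq 2$, an integer $s\geq2$ and a number $0<\gamma<1/(d+1)$. Unless stated otherwise, constants $C$ and $C_j$ depend only on $\omega,s,\gamma$ and on the index $j$. Composition is often written as a product.

\subsection{Towers and the cohomological equation}

By the transference theorems \cite[Chapter V]{cassels}, a badly approximable vector has two further properties:
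\begin{itemize}
\item $\|\langle n,\omega\rangle\|\geq c|n|^{-d}$ for all $n\in\Z^d\setminus\{0\}$;
\item for $0<a<1$, any $Ca^{-d}$ consecutive points of an $R$-orbit meet every ball of radius $a$.
\end{itemize}
Fix $c_0>0$ so small that, for all small $\delta>0$ and
$$T=\lfloor c_0\delta^{-d}\rfloor,$$
the balls $i\omega+B_{2\delta}$, $|i|\leq T$, are pairwise disjoint. For a smooth function $w$ on $\T^d$ with mean $\bar w$, let $Sw$ be the solution of
$$Z\circ R-Z=w-\bar w,\qquad Z(0)=0.$$

\begin{lemma}\label{cohom}
(a) $\|Sw\|_j\leq C_j\|w\|_{j+2d+1}$.

(b) If $w(z)=U(z/\delta)$, with $U$ supported in $B$, then $\|D^jSw\|_0\leq C_j\delta^{-j}\|U\|_{j+2d+1}$.
\end{lemma}

\begin{pf}
Part (a) follows from Fourier series. For (b), it is enough to find one solution bounded by $C\|U\|_{2d+1}$. The solution of mean zero then obeys such a bound too, and we can apply this to the derivatives of $U$.

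Put $w_0=w-\bar w$ and
$$Z_1=-\sum_{i=0}^{T-1}\Big(1-\frac{i+1}{T}\Big)w_0\circ R^i,\qquad w_1=\frac1T\sum_{i=0}^{T-1}w_0\circ R^i.$$
Then $Z_1\circ R-Z_1=w_0-w_1$. An orbit segment of length $T$ meets $B_\delta$ at most once, and $T|\bar w|\leq C\|U\|_0$. Hence $\|Z_1\|_0\leq C\|U\|_0$.

The mean zero solution $Z_2$ of $Z_2\circ R-Z_2=w_1$ has Fourier coefficients bounded by
$$\frac{C\delta^d(1+\delta|n|)^{-2d-1}\|U\|_{2d+1}}{T\,\|\langle n,\omega\rangle\|^2}.$$
The points $\langle n,\omega\rangle\in\T^1$ with $|n|\leq L$ are $c(2L)^{-d}$-separated, so $\sum_{0<|n|\leq L}\|\langle n,\omega\rangle\|^{-2}\leq CL^{2d}$. Summing over the dyadic shells with $L=2^i/\delta$, $i\geq0$, gives $\|Z_2\|_0\leq C\|U\|_{2d+1}$. The required solution is $Z_1+Z_2$.
\end{pf}

We also need a standard estimate for long compositions. The maps in it may depend on a parameter in a ball, and then the norms include the derivatives with respect to that parameter.

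\begin{lemma}\label{comp}
Let $F=(\id+W_n)\cdots(\id+W_1)$ and $F'=(\id+W'_n)\cdots(\id+W'_1)$ be compositions of smooth maps of $\R^d$. If $\sum\|W_i\|_{j+1}$ and $\sum\|W_i'\|_{j+1}$ are at most $K$, then
$$\|F-\id\|_{j+1}\leq K',\qquad \|F-F'\|_j\leq K'\sum\|W_i-W_i'\|_j,$$
where $K'$ depends on $K$ and $j$, but not on $n$.
\end{lemma}

\begin{pf}
Apply the discrete Gronwall inequality successively to the derivatives of orders $1,\dots,j+1$ of the partial compositions. This gives the first bound. The second follows by replacing one factor at a time.
\end{pf}

\subsection{Averages of inverse derivatives}

Let $\mathcal D$ be the group of $C^\infty$ diffeomorphisms of $\R^d$ that are isotopic to the identity by a smooth isotopy compactly supported in $B$. For $k\in\mathcal D$, put
$$A(k)=(Dk)^{-1}-I.$$
The next lemma is where we use $d\geq2$. What matters is that the coefficients are positive, since they will be lengths of time intervals.

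\begin{lemma}\label{cone}
Let $U$ be a smooth matrix valued function with compact support in $B$. For all $j$ and $\epsilon>0$, there are finitely many $k_\nu\in\mathcal D$ and $\mu_\nu>0$ such that
$$\sum\mu_\nu<\epsilon,\qquad \Big\|U-\sum\mu_\nu A(k_\nu)\Big\|_j<\epsilon.$$
\end{lemma}

\begin{pf}
As $d\geq2$, the diagonal matrices with entries $\pm1$ and determinant $1$ add up to zero. Multiplying them by a large number and adding a given matrix to one of them, we see that every matrix is a sum of matrices of positive determinant. Also, every function in $C_c^\infty(B)$ is a difference of two non-negative ones. So we may assume that $U=u\Lambda$, where $u\geq0$ and $\Lambda$ is a constant matrix with $\det\Lambda>0$.

Let $\beta$ be the indicator function of $B_a$ divided by its volume $|B_a|$. Take $a$ so small that $u*\beta$ is $C^j$-close to $u$ and $\operatorname{supp}u+B_{2a}\subset B$. Choose $k_\Lambda\in\mathcal D$, supported in $B_{2a}$, equal to $\Lambda^{-1}$ near $0$.

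For small $b>0$, let $E_b\in\mathcal D$ be a radial map whose profile $e$ satisfies $e(x)=bx$ for $x\leq a$, $e(x)=x$ for $x\geq a+b$, and $e'\geq b$. Then $|(DE_b)^{-1}|\leq1/b$. For $k=k_\Lambda E_b$, the function $bA(k)$ equals $\Lambda-bI$ on $B_a$. It is bounded on $B_{a+b}\setminus B_a$, and it is $O(b)$ elsewhere. Therefore
$$\frac{b}{|B_a|}A(k)\longrightarrow\beta\Lambda\quad\text{in }L^1,\text{ as }b\to0.$$
After convolution with $u$, the convergence holds in $C^j$. Now
$$u*A(k)=\int u(y)A(\tau_yk\tau_{-y})\,dy.$$
Riemann sums for this integral, multiplied by $b/|B_a|$, give the required combination. Their total weight tends to zero with $b$.
\end{pf}

\subsection{Programs and their responses}

Let $\mathcal P$ be the space of polynomial maps $P:\R^d\to\R^d$ of degree at most $s$ with $P(0)=0$. The space of \emph{errors} is $\mathcal T=\R^d\times\mathcal P$, with elements $t=(v,P)$. Later, $v$ will measure the error in the rotation vector, and $P$ the error in the conjugacy near the origin.

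Let $\mathcal V$ be the space of smooth vector fields with compact support in $B$. Let $\mathfrak g$ be the space of polynomials in $t$ of degree at most $s$, without constant term, with coefficients in $\mathcal V$. With the bracket truncated at degree $s$, it is a nilpotent Lie algebra. The expressions $\id+V(t)$, $V\in\mathfrak g$, form a group $\mathcal G$ under truncated composition. We regard them as $s$-jets at $t=0$ of families of diffeomorphisms. The map $\exp:\mathfrak g\to\mathcal G$ sends $V$ to the jet of the time one map of $V(t)$.

On $\mathfrak g$ and $\mathcal G$, the symbol $\|\cdot\|_j$ refers to the $C^j$ norms of the coefficients. All these operations involve finitely many sums, products and derivatives. So they are Lipschitz on bounded sets, with the loss of finitely many derivatives.

A \emph{block} consists of
\begin{itemize}
\item a smooth isotopy $(k_\theta)_{\theta\in[0,1]}$ in $\mathcal D$, with $k_0=\id$;
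\item two times $x<x'$ in $(-1,1)$;
\item two sites $a,a'\in B_{1/2}$.
\end{itemize}
Put $c=xv+P(a)$ and $c'=x'v+P(a')$. The \emph{response} of the block at the setting $\theta$ is the element of $\mathcal G$ given by the jet of
\begin{equation}\label{block}
(\tau_{-c'}\,k_\theta^{-1}\,\tau_{c'})\circ(\tau_{-c}\,k_\theta\,\tau_c).
\end{equation}
Thus a block performs a move and undoes it later, and its response records the mismatch caused by $t$.

A \emph{program} in an interval $I$ is a finite list of blocks whose times $x_1<x_1'<x_2<x_2'<\cdots$ lie in $I$. Each block has its own setting. The response of the program is the composition of the responses of the blocks, the earliest acting first.

Let $X$ be a compact metric space. We call a continuous map $F:X\to\mathcal G$ \emph{realizable} if the following holds. For all $j$ and $\epsilon>0$, there is $x_0>0$ such that every open interval $I\subset(-x_0,x_0)$ contains a program, with settings depending continuously on $p\in X$, whose response is within $\epsilon$ of $F(p)$ in the norm $\|\cdot\|_j$ for all $p$.

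Products of realizable maps are realizable, as we see by cutting $I$ in two. Realizability is also preserved by continuous changes of the parameter $p$, and by limits that are uniform in every norm $\|\cdot\|_j$.

\begin{lemma}\label{control}
If $X$ is a compact subset of a finite dimensional subspace of $\mathfrak g$, then $\exp:X\to\mathcal G$ is realizable.
\end{lemma}

\begin{pf}
Let $\mathfrak r$ be the set of $V\in\mathfrak g$ for which $p\mapsto\exp(pV)$, $p\in[-1,1]$, is realizable. Finitely many elements of $\mathfrak g$ generate a finite dimensional Lie algebra, in which the usual product formulas for sums and commutators converge uniformly on compact sets. These formulas show that $\mathfrak r$ is a Lie subalgebra. They also reduce the lemma to the equality $\mathfrak r=\mathfrak g$.

Fix $a\in B_{1/2}$, $b\in\R^d$ and a matrix valued function $U$ as in Lemma \ref{cone}. Put
$$e(t)=v+DP(a)b,\qquad V(t)(\xi)=U(\xi+P(a))\,e(t).$$
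We claim that the jet of $V$ belongs to $\mathfrak r$. Since $U$ can be replaced by $-U$, it is enough to treat $p\in[0,1]$.

A block with times $x,x+h$ and sites $a,a+hb$ has $c'-c=he(t)+O(h^2)$. So the map (\ref{block}) is
$$\xi\longmapsto\xi+h\,A(k_\theta)(\xi+xv+P(a))\,e(t)+O(h^2).$$
This holds with any number of derivatives in $(t,\xi)$, uniformly for $|t|\leq1$ and $\theta\in[0,1]$.

Given $I\subset(-x_0,x_0)$, use Lemma \ref{cone} to find $U'=\sum\mu_\nu A(k_\nu)$ close to $U$, with $\sum\mu_\nu<|I|/2$. Cut $I$ into $L$ equal pieces. In each piece, place one block for each $\nu$, with $h=\mu_\nu/L$ and with an isotopy ending at $k_\nu$. If all its settings equal $1$, the piece starting at time $x$ acts by
$$\xi\longmapsto\xi+\frac1L\,U'(\xi+xv+P(a))\,e(t)+O(L^{-2}).$$
With arbitrary settings it acts by $\id+O(L^{-1})$, and with settings $0$ it is the identity.

For $p\in[0,1]$, use the setting $1$ in the first $\lfloor pL\rfloor$ pieces, the setting $pL-\lfloor pL\rfloor$ in the next one, and $0$ in the others. These settings are continuous in $p$. By Lemma \ref{comp}, the distance from the response to $\exp(pV)$ in the norm $\|\cdot\|_j$ is at most
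$$K\big(x_0+\|U'-U\|_{j+s+1}\big)+O(L^{-1}).$$
Here $K$ does not depend on $I$, $U'$ or $L$, provided that $U'$ is close to $U$ and $L$ is large. Choosing first $x_0$, then $U'$ and finally $L$, we obtain the claim.

The linear part of $V$ in $t$ is $U\cdot(v+DP(a)b)$. The coordinates of $v$ and of the vectors $DP(a)b$ span the dual of $\mathcal T$, and $U$ is arbitrary. Hence every linear part is attained by an element of $\mathfrak r$.

Every element of $\mathcal V$ is a finite sum of brackets. Indeed, if $\beta\in C_c^\infty(B)$ equals $1$ near the support of $u$, then
$$2u\partial_i=[\beta\partial_i,\xi_iu\partial_i]+[u\partial_i,\xi_i\beta\partial_i].$$
By induction on $n$, it follows that each homogeneous element of $\mathfrak g$ of degree $n$ is the term of lowest degree of an element of $\mathfrak r$. Descending induction on the degree now gives $\mathfrak r=\mathfrak g$.
\end{pf}

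\subsection{The locking perturbation}

For small $\delta>0$, let $T$ be as above and $\ell=\delta^\gamma$. For $t=(v,P)$, put
$$R_v=\tau_{\omega+\delta v/T},\qquad \zeta_P(z)=z+\delta P(z/\ell)\quad(z\in B_{2\ell}).$$
If $\Psi$ is a diffeomorphism supported in $B_\ell$ and $t$ is small, we write $\Psi_t$ for $\zeta_P^{-1}\Psi\zeta_P$, extended to $\T^d$ by the identity.

\begin{proposition}\label{lock}
There is $t_0>0$ with the following property. For every sufficiently small $\delta$, there are a $C^\infty$ diffeomorphism $\Psi$ of $\T^d$, supported in $B_\ell\setminus B_\delta$, and $C^\infty$ diffeomorphisms $H_t$, $|t|\leq t_0$, such that:
\begin{enumerate}
\item[(a)] $\|\Psi-\id\|_j\leq C_j\delta^{\,d+1-j-(d+1)\gamma}$ for all $j\geq0$;
\item[(b)] $\|H_t-\id\|_0\leq C\delta$, and $\|D^jH_t^{\pm1}\|_0\leq C_j\delta^{1-j}$ for all integers $j\geq1$;
\item[(c)] $\|R_v\Psi_tH_t-H_tR\|_0\leq C|t|^{s+1}$;
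\item[(d)] $|\zeta_P(H_t(z))-z|\leq C(|t|^{s+1}+|z/\delta|^{s+1})$ for $|z|\leq\delta/2$.
\end{enumerate}
\end{proposition}

Note that $\Psi$ does not depend on $t$.

\medskip
\begin{pf}
{\it Step 1: the obstructions.} Let $\Phi=\id+U_t$ and $\Phi^-$ be elements of $\mathcal G$. We look for polynomials $Z_t$ and $\lambda(t)$ in $t$, of degree at most $s$ and without constant term, such that $Z_t(0)=0$ and, modulo terms of degree $s+1$ in $t$,
\begin{equation}\label{formal}
Z_t(z+\omega)-Z_t(z)=\frac{v-\lambda(t)}{T}+U_t\big(z/\delta+Z_t(z)\big).
\end{equation}
The coefficients of $Z_t$ are smooth maps $\T^d\to\R^d$, and those of $\lambda$ are vectors. The last term is extended by zero outside $B_\delta$.

As $U_0=0$, the part of degree $n$ of the last term involves only the parts of $Z_t$ of degree less than $n$. So (\ref{formal}) is solved degree by degree. The right side must have mean zero, that is,
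$$\lambda(t)=v+T\delta^d\int_BU_t\big(\xi+Z_t(\delta\xi)\big)\,d\xi,$$
and then $Z_t$ is obtained by applying $S$. By Lemma \ref{cohom}(b), the $C^j$ norms of the coefficients of $\xi\mapsto Z_t(\delta\xi)$ are bounded independently of $\delta$, in terms of finitely many derivatives of $\Phi$.

Put $\zeta_0(\xi)=\xi+P(\delta\xi/\ell)$. Let $\Theta(t,\xi)$ be the Taylor polynomial at $(0,0)$, of degree at most $s$ in $t$ and at most $s$ in $\xi$, of
\begin{equation}\label{jet}
\zeta_0\Big(\Phi^-_t\big(\xi+Z_t(\delta\xi)\big)\Big)-\xi.
\end{equation}
Define $\mathcal O_\delta(\Phi,\Phi^-)=(\lambda,\Theta)$. It lies in the finite dimensional space $\mathcal E$ of pairs $(M(t),Q(t,\xi))$ of $\R^d$-valued polynomials of these degrees that vanish at $t=0$. By Lemma \ref{cohom}(b), there is $j_0$ such that $\mathcal O_\delta$ is bounded and Lipschitz on bounded sets for the norm $\|\cdot\|_{j_0}$, uniformly in $\delta$.

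\medskip
{\it Step 2: choice of the programs.} Fix $\varphi\in C_c^\infty(B)$, non-negative and equal to $1$ near $0$. For $p=(M,Q)\in\mathcal E$, put
$$(\lambda,\Theta)=\mathcal N_\delta(p)=\mathcal O_\delta\big(\exp(\varphi M),\exp(\varphi Q)\big).$$
Use a subscript $n$ for the homogeneous part of degree $n$ in $t$. Then $\lambda_n$ is $T\delta^d(\int\varphi)M_n$ plus a polynomial in $M_1,\dots,M_{n-1}$. Also, $\Theta_n$ is $Q_n$ plus a polynomial in $M_1,\dots,M_n,Q_1,\dots,Q_{n-1}$. The coefficients of these polynomials are bounded uniformly in $\delta$, and $T\delta^d\to c_0$. So $\mathcal N_\delta$ is a homeomorphism of $\mathcal E$. The preimage of the closed unit ball lies in a compact set $X$ that does not depend on $\delta$.

By Lemma \ref{control}, the maps $p\mapsto\exp(\varphi Q)$ and $p\mapsto\exp(\varphi M)\exp(-\varphi Q)$ are realizable on $X$. Approximate the first by a program in $(-1,0)$, and the second by a program in $(0,1)$. Call their responses $\Gamma^-(p)$ and $\Gamma^+(p)$. By Step 1, we can arrange that
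\begin{equation}\label{half}
\big|\mathcal O_\delta\big(\Gamma^+(p)\Gamma^-(p),\Gamma^-(p)\big)-\mathcal N_\delta(p)\big|\leq\tfrac12
\end{equation}
for all $p\in X$ and all small $\delta$. These two programs are now fixed, and the constants below may depend on them.

\medskip
{\it Step 3: running the programs along an orbit.} Let
$$m=\big\lceil\delta^{(d+1)\gamma-d}\big\rceil.$$
For each pair (time, site) $=(x,a)$ occurring in the programs, list the first $m$ integers $i\geq xT$ such that
$$i\omega\in\ell a+B_{\ell/\log(1/\delta)}.$$
They lie in an interval of length at most $Cm\ell^{-d}\log^d(1/\delta)=o(T)$ that starts at $xT$. So for small $\delta$ the lists are disjoint and ordered like the times $x$. They are contained in $(-T,0)$ for the first program and in $(0,T)$ for the second.

Fix $p\in X$, and consider a block with isotopy $k$ and setting $\theta=\theta(p)$. To the $n$-th integer $i$ of its first list, assign
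$$\kappa_i=k_{\theta n/m}\,k_{\theta(n-1)/m}^{-1}.$$
To the integers of its second list, assign the inverses of these maps in reverse order. For all other $i$, put $\kappa_i=\id$.

Let $\Psi$ equal $\kappa_i$ in the chart $\xi\mapsto i\omega+\delta\xi$, $\xi\in B$, for each $|i|\leq T$. Let it be the identity elsewhere. It is supported in $B_\ell\setminus B_\delta$. As $\|\kappa_i-\id\|_j\leq C_j/m$, it satisfies (a), first for integer $j$ and then for all $j$ by interpolation.

Now use the charts $\chi_i(\xi)=R_v^i(\delta\xi)$. For $|t|\leq t_0$, with $t_0$ small, the sets $\chi_i(B)$, $|i|\leq T$, are disjoint and their union contains the support of $\Psi_t$. In the chart $\chi_i$, the map $\Psi_t$ becomes a diffeomorphism $\kappa_{i,t}$ supported in $B$. For a listed $i$, with $z_i$ the representative of $i\omega$ in $B_\ell$, it is
$$\kappa_{i,t}=(\zeta_i\tau_{iv/T})^{-1}\kappa_i\,(\zeta_i\tau_{iv/T}),\qquad \zeta_i(\xi)=\xi+P\Big(\frac{z_i+\delta\xi}{\ell}\Big).$$
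For the other $i$ it is the identity. Define
$$\Phi_t^-=\kappa_{-1,t}\cdots\kappa_{-T,t},\qquad \Phi_t^+=\kappa_{T,t}\cdots\kappa_{1,t},\qquad\Phi_t=\Phi_t^+\Phi_t^-.$$
All three are the identity at $t=0$.

There are $O(m)$ non-trivial factors, each of the form $\id+O(1/m)$ with all derivatives in $(t,\xi)$. By Lemma \ref{comp}, all partial products and their inverses have derivatives bounded uniformly in $\delta$ and $p$.

If $i$ is in the list of $(x,a)$, then $\zeta_i\tau_{iv/T}$ tends to $\tau_c$, with $c=xv+P(a)$, as $\delta\to0$. This convergence is uniform in $i$ and holds with all derivatives in $(t,\xi)$. Hence
$$\kappa_{i,t}=\tau_{-c}\kappa_i\tau_c+o(1/m).$$
The product of the maps $\tau_{-c}\kappa_i\tau_c$ over one list telescopes to a factor of (\ref{block}). By Lemma \ref{comp} again, the jets of $\Phi^\pm_t$ converge to $\Gamma^\pm(p)$, uniformly in $p$. They also depend continuously on $p$.

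\medskip
{\it Step 4: exact cancellation.} By (\ref{half}) and Step 3, for small $\delta$ the continuous map $\mathcal F(p)=\mathcal O_\delta(\Phi,\Phi^-)$ satisfies $|\mathcal F-\mathcal N_\delta|\leq1$ on $X$. Therefore
$$y\longmapsto y-\mathcal F(\mathcal N_\delta^{-1}(y))$$
sends the closed unit ball of $\mathcal E$ into itself. Brouwer's fixed point theorem gives $p\in X$ with $\mathcal F(p)=0$. We fix this $p$, and with it $\Psi$. So $\lambda=0$ and $\Theta=0$.

\medskip
{\it Step 5: the conjugacy.} Let $K_t$ be the identity outside the sets $\chi_i(B)$. In the chart $\chi_i$, let it be
$$\kappa_{i-1,t}\cdots\kappa_{-T,t}\quad\text{if }i\leq0,\qquad (\kappa_{T,t}\cdots\kappa_{i,t})^{-1}\quad\text{if }i\geq1.$$
In particular, it is $\Phi_t^-$ in the chart $\chi_0$. In passing from the chart $\chi_i$ to the chart $\chi_{i+1}$, the map $K_t^{-1}R_v\Psi_tK_t$ reads as the identity for $i\neq0$, and as $\Phi_t$ for $i=0$. Writing $\Phi_t=\id+U_t$, we get
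\begin{equation}\label{collected}
K_t^{-1}R_v\Psi_tK_t(z)=z+\omega+\delta v/T+\delta U_t(z/\delta).
\end{equation}

Put $H_t=K_t\circ(\id+\delta Z_t)$. After decreasing $t_0$, this is a diffeomorphism satisfying (b), by the bounds of Steps 1 and 3. As $\lambda=0$, equations (\ref{formal}) and (\ref{collected}) and Taylor's formula in $t$ give (c).

Finally, for $z=\delta\xi$ with $|\xi|\leq1/2$, the vector $\zeta_P(H_t(z))-z$ is $\delta$ times (\ref{jet}). The derivatives of (\ref{jet}) in $(t,\xi)$ are uniformly bounded, and $\Theta=0$. This gives (d).
\end{pf}

\section{Proofs}

\subsection{Proof of theorem \ref{main}}

Choose $0<\gamma<1/(d+1)$ with $(d+1)\gamma<d+1-r$. Put
$$D=6d+6,\qquad E=D+\frac{4(d+1)}{\gamma}+2,$$
and fix an integer $s>4E/\gamma$. For a small $\delta_0>0$, define
$$\delta_{n+1}=\delta_n^{4/\gamma}.$$
No constant below depends on $\delta_0$, $n$ or $\psi$.

For $n\geq1$, let $\Psi_n$ be given by Proposition \ref{lock} with $\delta=\delta_n$. Its support lies in $B_{\delta_{n-1}^4}\setminus B_{\delta_n}$, so these supports are disjoint and accumulate only at the origin. Set
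$$f_0=R,\qquad f_n=R\,\Psi_1\cdots\Psi_n.$$
By (a) and the choice of $\gamma$, the series $\sum\|\Psi_n-\id\|_r$ converges, and its sum tends to zero with $\delta_0$. Hence $f_n$ converges in $C^r$ to a diffeomorphism $f$, which is smooth outside the origin. All these maps lie in the given neighborhood of $R$ if $\delta_0$ is small.

Put $\eta=\delta_0^E$, and let $\|\psi-\id\|_s\leq\eta$. We construct $C^\infty$ diffeomorphisms $G_n$ such that $G_n=\id$ on $B_{\delta_n^2}$ and
\begin{equation}\label{ind}
G_n^{-1}\psi f_nG_n=R+u_n,\qquad\|u_n\|_0\leq\delta_n^E,\qquad\|u_n\|_s\leq\delta_n^{-2s}.
\end{equation}
For $n=0$, take $G_0=\id$. Assume (\ref{ind}) for some $n$, and write
$$\sigma=\delta_n,\qquad\delta=\delta_{n+1},\qquad \ell=\delta^\gamma=\sigma^4,\qquad u=u_n,\qquad\Psi=\Psi_{n+1}.$$
As $G_n$ is the identity on $B_{\ell}$, it commutes with $\Psi$. Thus
\begin{equation}\label{next}
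G_n^{-1}\psi f_{n+1}G_n=(R+u)\Psi.
\end{equation}
Interpolation between the two bounds in (\ref{ind}) gives
\begin{equation}\label{interp}
\|u\|_1\leq C,\qquad\|u\|_j\leq C\sigma^{-2j}\quad(2\leq j\leq s).
\end{equation}

\medskip
{\it Step 1: a normal form.} Write $w=O_*(\sigma^N)$ if $\|w\|_j\leq C_j\sigma^{N-3j}$ for all integers $j\geq0$. Smoothing $u$ at the scale $\sigma^3$ with a standard smoothing operator, we get $u^\flat=O_*(\sigma^E)$ such that
$$\|u-u^\flat\|_0\leq C\sigma^{3s}\|u\|_s\leq C\sigma^s.$$

Consider a map $R+\Delta+w$, where $\Delta$ is a constant vector with $|\Delta|\leq C\sigma^E$, and $w=O_*(\sigma^N)$ with $N\geq E$. Put $Y=Sw$ and $\Delta'=\Delta+\bar w$. By Lemma \ref{cohom}(a), $Y=O_*(\sigma^{N-D+3})$. Moreover,
\begin{multline*}
(R+\Delta+w)\circ(\id+Y)-(\id+Y)\circ(R+\Delta')\\
=\big[w\circ(\id+Y)-w\big]+\big[Y\circ R-Y\circ(R+\Delta')\big]=O_*(\sigma^{N+E-D}).
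\end{multline*}
So $\id+Y$ fixes the origin and conjugates our map to one of the same form, with $N$ increased by at least $1$.

Apply this $s$ times, starting from $R+u^\flat$. We obtain a vector $\Delta$ and a diffeomorphism $\zeta$ such that
\begin{equation}\label{normal}
\begin{gathered}
|\Delta|\leq C\sigma^E,\qquad\zeta(0)=0,\qquad\zeta=\id+O_*(\sigma^{E-D}),\\
\|(R+u)\zeta-\zeta(R+\Delta)\|_0\leq C\sigma^s.
\end{gathered}
\end{equation}

\medskip
{\it Step 2: locking.} Define $t=(v,P)$ by two requirements: $R_v=R+\Delta$, and $\zeta_P$ is the Taylor polynomial of degree $s$ of $\zeta$ at the origin. By (\ref{normal}) and the choice of $E$,
$$|t|\leq C\sigma^{E-D}\delta^{-d-1}=C\sigma^2\leq\sigma.$$
On $B_{2\ell}$ we have
$$|\zeta-\zeta_P|\leq C\ell^{s+1}\sigma^{-3(s+1)}\leq C\sigma^s.$$
The maps involved are uniformly Lipschitz, so it follows that $\|\zeta^{-1}\Psi\zeta-\Psi_t\|_0\leq C\sigma^s$.

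Put $H=\zeta H_t$. Using (\ref{normal}), the last estimate and Proposition \ref{lock}(c), we find, up to errors of size $C\sigma^s$,
$$(R+u)\Psi H=(R+u)\zeta\,(\zeta^{-1}\Psi\zeta)H_t\approx\zeta R_v\Psi_tH_t\approx\zeta H_tR.$$
Together with parts (b) and (d) of that proposition, this gives
\begin{equation}\label{almost}
\begin{gathered}
\|(R+u)\Psi H-HR\|_0\leq C\sigma^s,\qquad \|D^jH^{\pm1}\|_0\leq C_j\delta^{1-j}\quad(j\geq1),\\
|H(z)-z|\leq C\sigma^s\quad\text{for }|z|\leq3\delta^2.
\end{gathered}
\end{equation}

\medskip
{\it Step 3: completing the induction.} Let $\beta$ be a smooth function supported in $B_2$ and equal to $1$ on $B_1$. Put
$$\widehat H(z)=H(z)-\beta(z/\delta^2)\,\big(H(z)-z\big).$$
Then $\widehat H=\id$ on $B_{\delta^2}$, and $\|\widehat H-H\|_0\leq C\sigma^s$.

On $B_{3\delta^2}$ we have $|H-\id|\leq C\delta^3$ and $|D^2H|\leq C/\delta$. Hence $|DH-I|\leq C\delta$ on $B_{2\delta^2}$, and so $\|\widehat H-H\|_1\leq C\delta$. Therefore $\widehat H$ is a diffeomorphism. The Leibniz rule and (\ref{almost}) give
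\begin{equation}\label{tame}
\|D^j\widehat H^{\pm1}\|_0\leq C\delta^{2(1-j)}\qquad(1\leq j\leq s).
\end{equation}

Define $G_{n+1}=G_n\widehat H$, which is the identity on $B_{\delta^2}$. By (\ref{next}),
$$R+u_{n+1}=\widehat H^{-1}(R+u)\Psi\widehat H.$$
By (\ref{almost}) and the inequality $s>4E/\gamma$,
$$\|u_{n+1}\|_0\leq C\sigma^s\leq\delta^E.$$
The maps $\Psi$ and $R+u$ also satisfy the bounds (\ref{tame}), by Proposition \ref{lock}(a) and by (\ref{interp}). Bounds of this form are preserved, with another constant, by a composition of four maps. Thus
$$\|u_{n+1}\|_s\leq C\delta^{2-2s}\leq\delta^{-2s}.$$
This proves (\ref{ind}) for $n+1$, provided that $\delta_0$ is small enough.

\medskip
{\it Step 4: convergence.} At each stage, $\widehat H^{\pm1}$ has Lipschitz constant at most $C$, and
$$\|\widehat H-\id\|_0\leq C\sigma^{E-D}+C\delta\leq\sigma.$$
So $G_n^{\pm1}$ has Lipschitz constant at most $C^n$, and
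$$\|G_{n+1}^{\pm1}-G_n^{\pm1}\|_0\leq C^n\delta_n.$$
Hence $G_n$ and $G_n^{-1}$ converge uniformly to a homeomorphism $G$, homotopic to the identity, and to its inverse. Letting $n\to\infty$ in (\ref{ind}), we obtain $\psi f=GRG^{-1}$. This identity holds for the lifts as well.

If $\delta_n\leq|z-z'|<\delta_{n-1}$, the same estimates give
$$|G^{\pm1}(z)-G^{\pm1}(z')|\leq5C^n|z-z'|.$$
As $C^n$ is bounded by a fixed power of $\log(1/\delta_{n-1})$, both maps are H\"older continuous with every exponent smaller than $1$. \hfill$\Box$

\subsection{Proof of corollary \ref{cor1}}

Apply Theorem \ref{main} with $d=2$. The map $\psi f$ is conjugate to $R$, hence minimal, and $f\psi$ is conjugate to $\psi f$. Since $G-\id$ is bounded, the orbits of $\psi f$ in the plane stay at a bounded distance from those of $R$. Thus $\rho(\psi f)=\{\omega\}$. For the last assertion, take $\psi=\tau_c$ with $|c|\leq\eta$. \hfill$\Box$

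\subsection{Proof of corollary \ref{cor2}}

The maps $f_n$ in the proof of Theorem \ref{main} are $C^\infty$ and belong to $\mathcal U$, and $\eta$ does not depend on $n$. By (\ref{ind}), if $\psi f_n$ has a periodic point of period $q$, then $\|q\omega\|\leq q\delta_n^E$. For large $n$, this fails for every $q\leq q_0$. Take $g=f_n$. \hfill$\Box$

\subsection{Proof of proposition \ref{limits}}

Suppose that $f$ preserves Lebesgue measure. Then so does $\tau_cf$, and its mean displacement is $\omega+c$. This vector lies in the convex hull of $\rho(\tau_cf)$, so any non-trivial flow of translations will do.

Suppose now that $f=hRh^{-1}$, with $h$ of class $C^1$. Approximating $h_*\partial_1$ uniformly, we find a $C^\infty$ vector field along which the first coordinate of $h^{-1}$ has positive derivative everywhere. Let $\psi_\epsilon$ be its flow. For $\epsilon>0$, the first coordinate of the displacement of $h^{-1}\psi_\epsilon fh$ is bounded below by a constant larger than $\omega_1$. Hence $\omega\notin\rho(\psi_\epsilon f)$. \hfill$\Box$

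\end{document}
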